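# Diffusion for a supersonic quantum particle coupled to phonons in $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spinless lattice particle of fixed mass, weakly coupled to a thermal field of dispersive phonons, diffuses in $d\ge3$. No scaling limit is taken, and the particle may be much faster than the phonons, as an electron in a crystal is. We obtain the central limit theorem with convergence of all moments, the Green–Kubo formula, and return to equilibrium faster than any power of time. The large mass and the internal degree of freedom needed in [1, 2] are both removed. The form factor has to vanish near an explicit null set of momenta.

## 1 Introduction

An electron in a crystal is scattered by thermal lattice vibrations and is expected to diffuse. The standard Hamiltonian is
$$\varepsilon(P)+\int dq\,\omega(q)a_q^*a_q+\lambda\int dq\,\phi(q)\big(e^{-iqX}a_q^*+e^{iqX}a_q\big).\tag{1.1}$$
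Erdős [3] derived the linear Boltzmann equation from its continuum version, for times of order $\lambda^{-2}$ as $\lambda\to0$. Diffusion at fixed $\lambda$ was proved by De Roeck and Fröhlich [2] and by De Roeck and Kupiainen [1] for a modified model. There the mass is of order $\lambda^{-2}$ and scattering is due to an internal degree of freedom. The introduction of [1] singles out the removal of the large mass as the harder open problem. We solve it here for (1.1) itself.

There are two obstacles. A particle of fixed mass spreads coherently over $\lambda^{-2d}$ sites between collisions, so bounding diagrams by absolute values destroys the decay of the phonon correlations. Moreover, a fast particle can overtake and reabsorb a phonon that it emitted arbitrarily long ago. We use three properties of the model.

- **Recoil.** If few phonons are nearby, the collision operators satisfy free commutation relations in operator norm. This controls the dynamics somewhat beyond the time $\lambda^{-2}$, for every state of those phonons.
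- **Dispersion.** However the particle moves, few phonons remain in any given region.
- **Nonzero phonon velocity.** Collisions make the time-averaged velocity of the particle small. On long time scales the phonons therefore escape from it.

Our theorems do not contain those of [1], which allow phonons at rest and two temperatures.

## 2 The model

### 2.1 Dynamics and states

Fix $d\ge3$, a mass $m_p>0$ and an inverse temperature $0<\beta<\infty$. The particle has Hilbert space $\ell^2(\mathbb Z^d)$, and
$$\varepsilon(k)=m_p^{-1}\sum_i(2-2\cos k_i),\qquad v=\nabla\varepsilon .$$
The form factor $\phi$ is smooth, real and even on $\mathbb T^d$. The dispersion $\omega$ is even, and it is positive and real analytic near $\operatorname{supp}\phi$.

We work in infinite volume, in the Araki–Woods representation [4]. A momentum $q$ carries a sign $\sigma=\pm$, which is summed over in $\int dq$. Put $\omega(q,\sigma)=\sigma\omega(q)$ and
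$$g=\phi\,|1-e^{-\beta\omega}|^{-1/2},\qquad g_x(q)=e^{-iqx}g(q).$$
Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=L^2(\mathbb T^d\times\{\pm\})$, with vacuum $\Omega$ and number operator $N$. Then (1.1) becomes
$$H=\varepsilon(P)+H_f+\lambda\Phi(g_X),\qquad H_f=d\Gamma(\omega),\quad \Phi(f)=a(f)+a^*(f).$$
The vector $\Omega$ represents the thermal state. We call the quanta of $\mathcal F$ phonons. For a density matrix $\rho$ with finitely supported kernel, set
$$\rho_t=\operatorname{Tr}_{\mathcal F}\big[e^{-itH}(\rho\otimes|\Omega\rangle\langle\Omega|)e^{itH}\big].$$
The interacting Gibbs state $\langle\cdot\rangle_\beta$ is constructed in Section 3.2.

### 2.2 The Markov approximation

Let $\Delta(k,q)=\varepsilon(k-q)+\omega(q)-\varepsilon(k)$. Its zero set in $q$ is the *shell* of $k$. The Boltzmann generator is $\mathcal L=\mathcal J-w$, where
$$\mathcal Jf(k)=2\pi\int dq\,g(q)^2\,\delta(\Delta(k,q))\,f(k-q),\qquad w=\mathcal J1 .$$
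It is reversible for the probability measure $\pi(dk)\propto e^{-\beta\varepsilon(k)}dk$. Its diffusion matrix is defined by
$$\xi\cdot D_B\xi=\int_0^\infty\pi\big((\xi\cdot v)\,e^{t\mathcal L}(\xi\cdot v)\big)\,dt .$$

### 2.3 Results

**Assumption A (Dispersion).** On $\operatorname{supp}\phi$ we have $\nabla\omega\ne0$ and $\det\nabla^2\omega\neq0$.

**Assumption B (Energy shells).** Let $k\in\mathbb T^d$ and $q,p\in\operatorname{supp}\phi$.

1. $\Delta(k,\cdot)$ is not constant near $q$. If $\Delta(k,q)=0$, then $\nabla_q\Delta(k,q)\ne0$.
2. If $\Delta(k,q)=0$, the function $q'\mapsto\varepsilon(k-q'+p)-\varepsilon(k-q')$ is not constant on the shell near $q$.

**Assumption C (Fermi Golden Rule).** $w(k)>0$ for all $k$.

**Example (acoustic and optical phonons).** Take the dispersion used in [1], namely $\omega(q)=(m^2+\sum_i\sin^2(q_i/2))^{1/2}$. If $m=0$, let $m_p<4$ and $m_p\neq2\sqrt2$. Here $m_p<4$ says that the particle can exceed the speed of sound along an axis. If $m>0$, let $m_p$ be sufficiently small.

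In both cases there is a closed null set $\mathcal N\subset\mathbb T^d$ with the following property. Assumptions A–C hold for every $\phi$ supported off $\mathcal N$ that is nonzero on a sufficiently large compact subset of its complement. This is proved in Appendix B.

**Theorem 1 (Diffusion).** *Under Assumptions A–C there is $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$ and all $\xi\in\mathbb R^d$,*
$$\lim_{t\to\infty}\operatorname{Tr}\big[\rho_t\,e^{i\xi X/\sqrt t}\big]=e^{-\xi\cdot D\xi}.$$
*All moments of $X/\sqrt t$ converge to those of this Gaussian. The matrix $D$ is positive definite and, for some $c>0$,*
$$\xi\cdot D\xi=\frac12\int_{\mathbb R}\big\langle(\xi\cdot v)(t)\,(\xi\cdot v)\big\rangle_\beta\,dt,\qquad \lambda^2D=D_B+O(\lambda^c).$$

**Theorem 2 (Thermalization).** *Under the same conditions, for smooth $f$, every $K$ and $t\ge\lambda^{-3}$,*
$$\big|\operatorname{Tr}[\rho_tf(P)]-\langle f(P)\rangle_\beta\big|+\big|\langle v_i(t)v_j\rangle_\beta\big|\le C_Kt^{-K},$$
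*with $C_K$ independent of $\lambda$.*

### 2.4 Related work

**Fixed coupling.** Apart from [1, 2], diffusion is known for environments whose correlations decay exponentially in time, uniformly in space. Examples are independent reservoirs at each site [5, 6] and Markovian potentials [7]. Propagating phonons do not have this property.

**Scaling limits.** For the Anderson model, diffusion up to times $\lambda^{-2-\kappa}$ was proved in [8] and, without diagrams, in [9]. Assumption B(2) is a qualitative relative of the transversality condition of [3].

**Methods.** Several ideas are borrowed.

- That a diffusing particle is outrun by the field is the mechanism of [2].
- Free commutation relations for a recoiling particle were found, for vacuum correlations in the limit $\lambda\to0$, by Accardi, Lu and their collaborators [10].
- Operator norm bounds on collision operators were used for the Anderson model in [11]. Our dyadic subdivision is that of rough path theory [12].
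- The Liouvillian and its Gibbs vector are standard [13, 14].
- Section 4 adapts the Lax–Phillips semigroup [15].

### 2.5 Strategy of proof

In Section 3 we write expectation values as matrix elements of a unitary group. It describes the particle, a mirror particle and the phonons. The main step is to show that such a matrix element can be cut at intermediate times by a projection onto local states. A gap for the cut evolution then propagates from scale to scale, and the theorems follow (Section 4).

Cutting requires that the particle is slow, and that it emits phonons which the mirror cannot absorb. Sections 5 and 6 prove both on the first scale. Section 7 turns them into large deviation bounds for all times. Section 8 performs the cut, and Section 9 proves the gap on the first scale.

## 3 Formalism

### 3.1 Branches

Call $q$ *resonant* if $g(q)\neq0$ and $q$ lies on some shell. The resonant set contains a piece of hypersurface, and $\nabla\omega$ is a local diffeomorphism. Since $d-1\ge2$, two resonant points have nonparallel velocities. Fix $\delta>0$ small compared with the angle between them and with the minimal phonon speed.

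Take a fine smooth partition $\sum\vartheta_\alpha^2=1$ on $\operatorname{supp}\phi$, permuted by $q\to-q$. Replace $\mathfrak h$ by $\bigoplus_j\ell^2(\mathbb Z^d)$, with *branches* $j=(\alpha,\sigma)$ and form factors $g_j=\vartheta_\alpha g(\cdot,\sigma)$. This changes neither the field correlations nor $\rho_t$.

Each branch has a smooth cutoff $0\le\chi_j\le1$ equal to $1$ on $\operatorname{supp}g_j$. It is supported in a ball on which $\nabla\omega$ is bi-Lipschitz and within $\delta/2$ of a constant $\mathbf u_j$. Outside that ball we modify $\omega$ to be smooth. We write $\chi=\oplus\chi_j$, and $N_j$ and $\mathcal J_j$ for the contributions of branch $j$ to $N$ and $\mathcal J$.

For smooth $h$ supported in this ball, stationary and nonstationary phase give
$$|(e^{-is\omega}h)(y)|\le C\langle s\rangle^{-d/2},\qquad |(e^{-is\omega}h)(y)|\le C_K(1+|s|+|y|)^{-K}\ \text{ if }|y-s\mathbf u_j|\ge\delta|s|.\tag{3.1}$$
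A branch is *active* if $\mathcal J_j\ne0$. For every $z\in\mathbb R^d$ some active branch is *transversal* to $z$, meaning that
$$|z-s\mathbf u_j|\ge c(|z|+|s|)\quad\text{for all }s\in\mathbb R,\qquad c\gg\delta.\tag{3.2}$$

### 3.2 The mirror particle and the Gibbs vector

Let $\tilde g=e^{-\beta\omega/2}g$. On $\mathcal H=\ell^2\otimes\ell^2\otimes\mathcal F$, with a second particle $(\tilde X,\tilde P)$, set
$$L=H-\varepsilon(\tilde P)-\lambda\Phi(\tilde g_{\tilde X}).$$
The function $\tilde\zeta(x,s)=\langle e^{is\omega}\tilde g_x,g_0\rangle$ is real and even in $x$ and in $s$. So the fields coupled to the two particles commute, also at complex times. In the interaction picture $e^{-itL}$ is therefore a product $U(t,0)\tilde U(t,0)$ of two commuting evolutions.

Complex conjugation in position space reverses time. Combined with $\sigma\to-\sigma$ and the exchange of the particles, it interchanges $U$ and $\tilde U$. Every estimate for $U$ thus has a mirror version and a backward version.

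Let $\mathsf T_x$ translate the whole system, and let $\mathcal H_0$ be the subspace $X=0$. The fibers of $e^{-itL}$ are the unitary groups
$$W_p(t)=\sum_xe^{ipx}\,\mathsf T_{-x}1[X=x]\,e^{-itL}\quad\text{on }\mathcal H_0 .$$
Other translation invariant operators act on $\mathcal H_0$ through their fiber at $p=0$. In this sense $W_p$ has generator $L+\varepsilon(P-p)-\varepsilon(P)$.

Let $\mathbf 1=\delta_0\otimes\delta_0\otimes\Omega$ and $\tilde H=H_f-\varepsilon(\tilde P)-\lambda\Phi(\tilde g_{\tilde X})$. The operator $E=e^{\beta\tilde H/2}e^{-\beta H_f/2}$ and its inverse are Dyson series in mirror operators. They converge on $\bigcap_{r>1}\operatorname{Dom}r^N$, a domain which contains all our vectors. Then
$$LE\mathbf 1=e^{\beta\tilde H/2}\Big(\tilde H+e^{-\beta H_f/2}\big(\varepsilon(P)+\lambda\Phi(g_X)\big)\Big)\mathbf 1=0 .$$
Set $\Omega_\beta=E\mathbf 1/\|E\mathbf 1\|$ and $\langle A\rangle_\beta=\langle\Omega_\beta,A\Omega_\beta\rangle$. Let $P_\beta$ be the projection onto $\Omega_\beta$. The vacuum sector of $\mathcal H_0$ is $L^2(\mathbb T^d)$, with projection $P_{\rm vac}$. Up to $O(\lambda)$, $\Omega_\beta$ is the normalized function $e^{-\beta\varepsilon/2}$ in this sector.

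View $\rho$ as a vector in $\ell^2\otimes\ell^2$. For a particle observable $A$ we have $\operatorname{Tr}[\rho_tA]=\sum_x\langle\mathsf T_x\mathbf 1,A(t)\rho\otimes\Omega\rangle$. Since $A(t)=e^{itL}Ae^{-itL}$ commutes with $E$,
$$\operatorname{Tr}[\rho_te^{ipX}]=\langle\Omega_\beta,W_p(t)\psi_p\rangle,\qquad \operatorname{Tr}[\rho_tf(P)]=\langle\bar f(P)\Omega_\beta,W_0(t)\psi_0\rangle.\tag{3.3}$$
Here $\psi_p=\|E\mathbf 1\|\sum_xe^{ipx}\mathsf T_{-x}1[X=x](E^{-1})^*\rho\otimes\Omega$. It is a trigonometric polynomial in $p$, and $\langle\Omega_\beta,\psi_0\rangle=1$.

### 3.3 Scales and a priori bounds

We choose small exponents $c_0\gg c_1\gg c_2\gg\kappa$ in this order, and $\lambda_0$ last. In expressions $\lambda^c$ and $M^C$, the exponents do not depend on $\kappa$. Put
$$M_0=\lambda^{-\kappa},\qquad \Lambda=\lambda^{-7d(d+2)},\qquad M_1=\Lambda^6 .$$
A *scale* is either $M=M_0$ (the first scale) or any $M\ge M_1$ (a large scale).

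A quantity is *polynomial* if it is $O(M^K)$ for some $K$. It is *negligible* if it is $O(M^{-K})$ for all $K$, uniformly in $\lambda$. The sign $\approx$ means equality up to a negligible error. At each scale all times are polynomial. We say that "$N\le n$ on $\varphi$" if $1[N>n]\varphi\approx0$.

**Finite speed.** Let $1_x(t)$ be the interaction picture projection onto $X=x$. Conjugation by an exponential of $X$ gives
$$\|1_{x'}(t)U(t,s)1_x(s)\|\le e^{C|t-s|-|x'-x|}.\tag{3.4}$$
Sums over positions therefore have only polynomially many relevant terms, and they preserve negligible errors.

**Pull-through.** Regard $a$ as a map $\mathcal H\to\mathfrak h\otimes\mathcal H$. Then
$$[a,U(t,s)]=-i\lambda\int_s^tdu\sum_ye^{iu\omega}g_y\otimes U(t,u)1_y(u)U(u,s).\tag{3.5}$$
We call $(y,u)$ the *vertex* at which the phonon is emitted. For a projection $b$ on $\mathfrak h$, let $a_b=(b\otimes1)a$ and $N_b=d\Gamma(b)$. Iterating (3.5) gives
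$$\|\mathrm{ad}_{a_b}^mU(t,s)\|\le\Big(\lambda\int_s^t\sup_y\|be^{iu\omega}g_y\|\,du\Big)^m.\tag{3.6}$$
The number $\|a_b^{\otimes m}\varphi\|^2$ is a factorial moment of $N_b$. Hence, for $\gamma\ge1$ and any fixed $\epsilon>0$,
$$\|a_b^{\otimes m}\varphi\|\le C_m\gamma^m\ \text{ for all }m\quad\Longrightarrow\quad N_b\le M^\epsilon\gamma^2\ \text{ on }\varphi.\tag{3.7}$$
For a set $B$ of sites, possibly depending on the branch, let $b(B,t)=e^{it\omega}1_Be^{-it\omega}$. Its number operator $N_{B,t}$ counts the phonons in $B$ at time $t$.

**Localization.** Let $U^b$ be the evolution with each $e^{iu\omega}g_y$ replaced by $be^{iu\omega}g_y$. It acts trivially on the second factor of $\mathcal F(b\mathfrak h)\otimes\mathcal F(b^\perp\mathfrak h)$, and
$$\|(U-U^b)(t,s)\varphi\|\le\lambda\int_s^tdu\sum_y\|\Phi(b^\perp e^{iu\omega}g_y)1_y(u)U(u,s)\varphi\|.\tag{3.8}$$
Take $b=b(B,s)$. Suppose that $B$ contains, in the sense of (3.1), the modes of all vertices that the particle visits with non-negligible amplitude. By (3.4), a ball of radius $C(t-s)+M$ about its initial position suffices. Then (3.8) is negligible for vectors with polynomially many phonons.

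Apply this both to $\varphi$ and to vectors in $\mathcal F(b\mathfrak h)\otimes\Omega$. It follows that an operator bound for $U$ on the subspace $N\le n$ also holds on $\varphi$, provided $N_b\le n$ on $\varphi$.

## 4 Induction on scales

### 4.1 Induction hypotheses

Let $B_M$ be the ball of radius $\lambda^{-2}M^8$ about the origin. On $\mathcal H_0$ define the contractions
$$Q_M=\Gamma(\chi1_{B_M})\,1[|\tilde X|\le\lambda^{-2}M^7]\,1[N\le M^{18}],\qquad\Pi_M=Q_MQ_M^* .$$
A vector $Q_M\varphi$ with $\|\varphi\|\le1$ is called *$M$-local*. Put $T_{M_0}=\lambda^{-2}M_0^9$, and $T_M=3M^{40d}$ on large scales.

The vectors $\Omega_\beta$, $f(P)\Omega_\beta$ and $\psi_p$ are *quasi-local*. By this we mean that, at each scale, $\psi\approx\Pi_M\psi$, and $\psi$ is negligibly close to a bounded multiple of an $M$-local vector with $N\le M^{1/2}$. Indeed, the term of order $n$ in their Dyson series has norm at most $C^n/\sqrt{n!}$. It contains at most $n$ phonons, created within distance $O(n)$ of the origin.

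**Definition 4.1.** A pair $(\psi,t)$ is *regular* at scale $M$ in the following two cases.

- (i) $\psi$ is $M'$-local for some $M'\ge\max(M,M_1)$, and $t\ge M'^{40d}$.
- (ii) $M=M_0$, $\psi$ is $M$-local with $N\le M^{1/2}$, and $t\ge T_M$.

The pair is *slow* if it is regular, or if $M=M_0$, $\psi$ is $M$-local and $t\ge T_M/3$.

**Proposition 4.2 (Cutting).** *If $(\psi,t)$ is regular and $(\psi',t')$ is slow at scale $M$, then uniformly in real $p$,*
$$\langle\psi',W_p(t')(1-\Pi_M)W_p(t)\psi\rangle\approx0 .$$

The quantity that we follow through the scales is
$$\epsilon(M)=\|Q_M^*(W_0(T_M)-P_\beta)Q_M\| .$$
Let $\mathcal L_s=e^{-\beta\varepsilon/2}\mathcal Le^{\beta\varepsilon/2}$. It is self-adjoint on $L^2(\mathbb T^d)$, with a simple eigenvalue $0$ and a gap (Lemma A.1).

**Proposition 4.3 (First scale).** *We have $\epsilon(M_0)\le\lambda^c$. Moreover, for $t\le\lambda^{-2}M_0^{11}$,*
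$$\|P_{\rm vac}W_0(t)P_{\rm vac}-e^{\lambda^2t\mathcal L_s}\|\le\lambda^c.\tag{4.1}$$

These propositions are proved in Sections 8 and 9.

### 4.2 The induction step

Apply Proposition 4.2 repeatedly, starting from the latest time. The vector on the right is then always the uncut one. For polynomial $k$ this gives
$$\langle\psi',W_p(t'+kT_M+t)\psi\rangle\approx\langle\psi',W_p(t')Q_MZ_p^kQ_M^*W_p(t)\psi\rangle,\qquad Z_p=Q_M^*W_p(T_M)Q_M.\tag{4.2}$$
Up to negligible errors, $Q_M^*\Omega_\beta$ is a unit vector fixed by $Z_0$ and $Z_0^*$. Suppose that $\epsilon(M)\le\frac12$, and take $k=\lceil M\rceil$. Then $Z_0^k\approx Q_M^*P_\beta Q_M$. At $p=0$ the right side of (4.2) is therefore $\approx\langle\psi',P_\beta\psi\rangle$.

Given a large scale $M'$, use this with $M=M_0$ if $M'\le M_1^2$, and with $M=M'^{1/2}$ otherwise. We have $T_{M'}\ge2M'^{40d}+kT_M$, so $\epsilon(M')$ is negligible. In particular $\epsilon(M')\le\frac12$ if $\lambda_0$ is small, uniformly in $M'$. By induction, $\epsilon(M)$ is negligible on all large scales.

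For quasi-local $\psi,\psi'$ we conclude that
$$|\langle\psi',(W_0(t)-P_\beta)\psi\rangle|\le C_Kt^{-K}\qquad(t\ge\lambda^{-2}M_0^{11}).\tag{4.3}$$
For $t\ge T_{M_1}$, choose $M$ with $T_M=t$. For smaller $t$, use (4.2) on the first scale with case (ii).

### 4.3 Proof of the main theorems

Theorem 2 follows from (3.3) and (4.3), since $\langle v\rangle_\beta=0$ by reflection symmetry.

Let $C_{ij}(t)=\langle v_i\Omega_\beta,W_0(t)v_j\Omega_\beta\rangle$. Use (4.1) up to time $\lambda^{-2}M_0^{11}$ and (4.3) afterwards. This shows that the Green–Kubo integral converges and that $\lambda^2D=D_B+O(\lambda^c)$. The matrix $D_B$ is positive definite because $\xi\cdot v\not\equiv0$ for $\xi\neq0$.

Now fix $\lambda$ and let $t\to\infty$. Put $n=\lfloor t^{4/5}\rfloor$ and $T=t/n$, and choose $M$ with $T_M=T$. By (3.3) and (4.2),
$$\operatorname{Tr}[\rho_te^{ipX}]\approx\langle Q_M^*\Omega_\beta,Z_p^nQ_M^*\psi_p\rangle.\tag{4.4}$$
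The operator $Z_0$ is negligibly close to a rank one projection. For complex $|p|\le c/T$ we have $\|Z_p-Z_0\|\le C|p|T$. So $Z_p$ has a simple eigenvalue $z(p)$, analytic in $p$. The complementary part of $Z_p$ has norm $O(|p|T)$, up to a negligible term.

To find $z(p)$, let $F_p(s)=\langle\Omega_\beta,W_p(s)\Omega_\beta\rangle$. Expanding the generator in $p$ gives
$$F_p(s)=1-\tfrac{is}2\,p\cdot\langle\nabla^2\varepsilon\rangle_\beta\,p-\int_0^s(s-u)\,p\cdot C(u)p\,du+O(|p|^3s^3).$$
By (4.2) and (4.3), up to negligible errors,
$$z(p)=\frac{F_p(4T)}{F_p(3T)}+O(|p|^3T^3)=1-T\,p\cdot\hat Dp+O(|p|^3T^3),\qquad \hat D=\int_0^\infty C+\tfrac i2\langle\nabla^2\varepsilon\rangle_\beta .$$
This holds first for real $p$. It determines the Taylor coefficients of $z$ up to second order, so it extends to complex $p$.

Take $p=\xi/\sqrt t$. Then $n|p|^3T^3\to0$, and the right side of (4.4) tends to $e^{-\xi\cdot\hat D\xi}$ locally uniformly on $\mathbb C^d$. An even limit of characteristic functions is real, so $\xi\cdot\hat D\xi=\xi\cdot D\xi$.

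The error in (4.4) is negligible for real $p$, and its derivatives of order $m$ are $O(t^m)$. By interpolation these derivatives are negligible too. Hence all moments converge. ∎

## 5 Estimates on the first scale: few phonons

In Sections 5, 6 and 9 we take $M=M_0$.

We use the following *sublevel estimate*. Let $F(u,\alpha)$ be real analytic near a compact set, and suppose that $F(\cdot,\alpha)$ is nowhere locally constant on it. Then, on a neighbourhood of that set,
$$|\{u:|F(u,\alpha)-e|\le\eta\}|\le C\eta^c\quad\text{uniformly in }\alpha\text{ and }e.$$
Indeed, near each point some directional derivative of positive order is nonzero, and van der Corput's sublevel lemma applies.

### 5.1 Collision operators

For a time interval $J$, let $U_J$ be the evolution over $J$ and $\mu_J=\lambda|J|^{1/2}$. Define $G_J:\mathcal H\to\mathfrak h\otimes\mathcal H$ by
$$(G_J\varphi)(q)=e^{-iqX}G_J(P,q)\varphi,\qquad G_J(k,q)=\lambda g(q)\int_Je^{is\Delta(k,q)}ds .$$
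Set $A_J^*=a^*G_J$ and $A_J=G_J^*a$. The first order term of $U_J$ is $-i(A_J+A_J^*)$.

**Lemma 5.1.** *Let $|J|,|J'|\le\lambda^{-2}$.*

- *(a) $\|G_J\|\le C\mu_J$. If $q$ is restricted to a ball of radius $r$, the bound is $Cr\mu_J$.*
- *(b) $G_J^*f(P)G_{J'}=\lambda^2|J\cap J'|\,\mathcal Jf(P)+O(\lambda^2|\log\lambda|\,\|f\|_{C^1})$.*
- *(c) $\|G_J^*f(P)A_{J'}^*(N+1)^{-1/2}\|\le C\min(|J|,|J'|)^{-c}\mu_J\mu_{J'}\|f\|_\infty$.*

*Proof.* We have $|G_J|\le\lambda|g|\min(|J|,2/|\Delta|)$. By Assumption B(1), $\Delta$ can be used as a coordinate near the shell. A ball of radius $r$ meets each nearby level set in area at most $Cr^{d-1}\le Cr^2$. This gives (a).

For (b), the image of the measure $g(q)^2f(k-q)\,dq$ under $\Delta$ has a Lipschitz density near $0$. If we replace this image by the constant density at $0$, Plancherel's theorem gives the main term. The error is logarithmic.

For (c), write $G_J^*fA_{J'}^*=a^*\mathcal X$, where $\mathcal X$ acts on the particle and one phonon. At total momentum $k$ its kernel is
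$$\mathcal X(q,q')=\overline{G_J(k-q,q')}\,f(k-q-q')\,G_{J'}(k-q',q).$$
By Cauchy–Schwarz, a kernel $F(q,q')F'(q,q')$ has norm at most $\sup_q\|F(q,\cdot)\|\,\sup_{q'}\|F'(\cdot,q')\|$.

Let $\eta=\min(|J|,|J'|)^{-1/2}$. The part of either $G$ with $|\Delta|>\eta$ has norm at most $C\lambda\eta^{-1/2}$, which is acceptable. In the remaining part, put both conditions $|\Delta|\le\eta$ into the first factor.

Fix $q$ and a level set of $\Delta(k-q,\cdot)$. By Assumption B(2) and the sublevel estimate, the condition $|\Delta(k-q',q)|\le\eta$ confines $q'$ to area at most $C\eta^c$ on it. So the first factor has norm at most $C\mu_J\eta^{c/2}$. ∎

Call $J$ *long* if $\lambda^{-c'}\le|J|\le\lambda^{-2}$. The constant $c'>0$ is fixed in the next proof. For the rest of this section, operator norms are taken on the subspace $N\le\lambda^{-c_0}$. All products that we estimate raise $N$ by much less than $\lambda^{-c_0}$.

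Since $aA_{J'}^*=G_{J'}+A_{J'}^*a$, for long intervals and small $c_0$ we obtain
$$A_Jf(P)A_{J'}^*=\lambda^2|J\cap J'|\,\mathcal Jf(P)+O(\lambda^{c_0}\mu_J\mu_{J'}\|f\|_{C^1}).\tag{5.1}$$
In particular $\|A_J\|,\|A_J^*\|\le C\mu_J$, with no factor $\sqrt N$.

### 5.2 One time step

Let $\Sigma(k)=\int dq\,g^2(0+i\Delta)^{-1}$. It is smooth by Assumption B(1), and $\operatorname{Re}\Sigma=w/2>0$.

**Lemma 5.2.** *Let $\lambda^{-1/4}\le|I|\le\lambda^{-2}/M$, $\mu=\mu_I$ and $S=e^{-\mu^2\Sigma(P)}$. Then*
$$U_I=S+V^++V^0+V^-+O(\mu^{5/2}+\lambda^{c_0}\mu^2),$$
$$V^+=-iA_I^*-\sum A_J^*A_{J'}^*,\qquad V^0=-\sum A_J^*A_{J'},\qquad V^-=-iA_I-\sum A_JA_{J'} .$$
*The sums run over pairs of disjoint long subintervals of $I$, and $\sum\mu_J\mu_{J'}\le C\mu^2|\log\lambda|$.*

*Proof.* Let $U_J^{(1)}$ and $U_J^{(2)}$ be the first two Dyson terms, and let $\tau=|I|$. Halve $I$ repeatedly, down to a length $\tau_1$ which is a small power of $\tau$. Then
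$$U_I^{(2)}=\sum_{\text{siblings}}U_J^{(1)}U_{J'}^{(1)}+\sum_{|J|=\tau_1}U_J^{(2)} .$$
Put this in normal order. The total contraction is
$$-\lambda^2\int dq\,g^2\int_0^\tau(\tau-s)e^{-is\Delta}ds=-\mu^2\Sigma+O(\lambda^2).$$
In the first sum, Lemma 5.1(c) lets us drop the normal ordered part of $A_JA_{J'}^*$.

In the second sum, the normal ordered terms have kernels bounded by $C\lambda^2\tau_1^2\,|\sum_{l<\tau/\tau_1}e^{il\tau_1e}|$. Here $e(q,q')$ is the energy change at fixed total momentum. By Assumption B(1) and the sublevel estimate, the set where $\operatorname{dist}(\tau_1e,2\pi\mathbb Z)\le\tau^{-1/2}$ has measure at most $C\tau_1\tau^{-c}$. So for a small enough power $\tau_1$, the kernels have $L^2$ norm $O(\mu^2\tau^{-c})$. This choice fixes $c'$. The operators are bounded by $N+2$ times that norm.

It remains to bound $R_J=U_J-1-U_J^{(1)}-U_J^{(2)}$. Let $r(s,n)$ be its norm on $N\le n$ when $|J|=s$. The group law and the bounds just obtained give
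$$r(2s,n)\le(2+C\mu_J)\,r(s,n+2)+C\mu_J^3|\log\lambda| .$$
For $s$ of order $\lambda^{-1/4}$, Duhamel's formula gives $r\le C(\lambda s)^3n^{3/2}\le\lambda^{1/4}\mu_J^2$. Iterating up to $s=\tau$ proves the claim. ∎

For shorter intervals we use the Dyson series directly. Altogether,
$$\|(U_J-1)1[N\le n]\|\le C\sqrt n\,\mu_J\qquad(M\le n\le M^C,\ |J|\le\lambda^{-2}/n).\tag{5.2}$$

### 5.3 Absorption precedes emission

Let $\mu$ be of order $\lambda^{c_1}$ or $\lambda^{c_2}$. Divide $[0,t]$, with $t\le\lambda^{-2}M^C$, into $\nu\le M^C\mu^{-2}$ steps of length $\mu^2\lambda^{-2}$. Powers of $\nu$ are absorbed by $\lambda^{c_0}$.

We also allow $\varepsilon(P)$ to be replaced by $\varepsilon(P+\lambda^2p)$, with $p$ real and small. This adds $\lambda^2p\cdot v+O(\lambda^4)$ to $H$. By Duhamel's formula, Lemma 5.2 remains valid with $S=e^{-\mu^2(\Sigma+ip\cdot v)}$. For small complex $p$, the powers $S^k$ are bounded in $C^1$ and decay like $e^{-c\mu^2k}$. Define
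$$\mathcal C_{ki}=(S+V_k^+)\cdots(S+V_{i+1}^+),\qquad\mathcal A_{ki}=(S+V_k^-)\cdots(S+V_{i+1}^-),$$
$$\mathcal V_k=\mathcal A_{k0}+\sum_{i=1}^k\mathcal C_{ki}(V_i^++V_i^0)\mathcal A_{i-1,0}.$$

**Lemma 5.3.** *Let $\gamma\ge0$. Suppose that a smooth function $\frac12\le F\le2$ satisfies*
$$\big(\mathcal L+2\operatorname{Im}p\cdot v-(1-e^{-2\gamma})\mathcal J_j\big)F\le\alpha F .$$
*Then the norms of $e^{-\gamma N_j}\mathcal C_{ki}e^{\gamma N_j}$ and $e^{\gamma N_j}\mathcal A_{ki}e^{-\gamma N_j}$ are at most $C\nu e^{\alpha\mu^2(k-i)}$ if $\alpha\ge0$. They are at most $C\nu(e^{-c\mu^2(k-i)}+\lambda^{c_0/4})$ if $\alpha<0$.*

*Proof.* The conjugation multiplies $g_j$ by $e^{-\gamma}$ in $V^+$. Relation (5.1) then holds with $\mathcal J$ changed accordingly. Since
$$\mathcal C_{ki}=S^{k-i}+\sum_l\mathcal C_{kl}V_l^+S^{l-1-i},$$
it suffices to bound $\varphi_k=\mathcal C_{kl}V_l^+\varphi$. Put $\varphi_{l-1}=\varphi$. Then $\varphi_k=\sum_{l\le m\le k}S^{k-m}V_m^+\varphi_{m-1}$.

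Every term of this sum begins with a creation operator from a step before $k+1$. By (5.1), $(V_{k+1}^+)^*FS\varphi_k$ is therefore $O(\lambda^{c_0}\nu\max_m\|\varphi_m\|)$. Also by (5.1),
$$S^*FS+(V^+)^*FV^+\le(1+\alpha\mu^2+C\mu^{5/2})F .$$
So $e_k=\langle\varphi_k,F\varphi_k\rangle$ satisfies
$$e_{k+1}\le(1+\alpha\mu^2+C\mu^{5/2})e_k+C\lambda^{c_0}\nu\max_{m\le k}e_m .$$
This gives the bounds on $\mathcal C$. The adjoint of $\mathcal A$ is a product of the same type, in reversed time order. ∎

**Lemma 5.4.** *For real $p$, $\|U(t,0)-\mathcal V_\nu\|\le M^C\mu^{1/2}$.*

*Proof.* By Lemma 5.3 with $F=1$,
$$\mathcal V_k-\mathcal A_{k0}=\sum S^lA_J^*R,\qquad\sum\mu_J\|R\|\le\nu^C,\tag{5.3}$$
where all $J$ lie in the first $k$ steps. The definition of $\mathcal V$ gives
$$(S+V_{k+1}^++V_{k+1}^0+V_{k+1}^-)\mathcal V_k-\mathcal V_{k+1}=(V_{k+1}^0+V_{k+1}^-)(\mathcal V_k-\mathcal A_{k0}).$$
This is $O(\lambda^{c_0}\nu^C)$ by (5.1). Now telescope, with the unitary evolution on the left. Use Lemma 5.2 and, inductively, $\|\mathcal V_k\|\le2$. ∎

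**Proposition 5.5.**

- *(a) Let $T=\lambda^{-2}M^{1/4}$ and $h\in C_c^\infty(\mathbb R^d)$. Then $\|[h(X/T),e^{-iTH}]\|\to0$ as $\lambda\to0$.*
- *(b) Let $T=\lambda^{-2}M^6$, and let $j$ be active. Then $\|1[N_j\le5M^5]\,U(T,0)\,1[N_j\le5M^5]\|\le\lambda^c$.*

*Proof.* (a) Let $p=\zeta e$, with $e$ a real unit vector, and let $\eta>0$. By Lemma A.1 there is a smooth $f$ with $|\mathcal Lf+e\cdot v|\le\eta$. Take $F=1+2f\operatorname{Im}\zeta$. On a small enough disc $|\zeta|\le\theta$, Lemma 5.3 applies with $\alpha=4\eta\theta$.

So the analytic function $\mathcal V_\nu(\zeta)$ has norm at most $e^{5\eta\theta\lambda^2T}$ on this disc. By Lemma 5.4 its norm is at most $2$ for real $\zeta$. The two constants theorem bounds it by an absolute constant for $|\zeta|\le(\eta\lambda^2T)^{-1}$.

Apply Cauchy's estimate and Lemma 5.4 at $p=\xi/(\lambda^2T)$. We get
$$\|e^{-i\xi X/T}e^{-iTH}e^{i\xi X/T}-e^{-iTH}\|\le C\eta|\xi|+o(1).$$
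Since $\eta$ is arbitrary, Fourier inversion gives (a).

(b) Let $w_j=\mathcal J_j1$. Choose $f$ with $\mathcal Lf-w_j\le-\pi(w_j)/2$, and take $F=1+(1-e^{-2\gamma})f$. For a small fixed $\gamma>0$, Lemma 5.3 applies with $\alpha<0$. So a conjugated product over a time $\lambda^{-2}M^{1/2}$ has norm at most $1/e$.

In each term of $\mathcal V_\nu$, either $\mathcal C$ or $\mathcal A$ covers a time at least $T/3$. Multiplied by the adjacent projection, that factor has norm at most $e^{5\gamma M^5-cM^{11/2}}$. Now apply Lemma 5.4. ∎

## 6 Estimates on the first scale: histories

### 6.1 Admissible vectors

For $f\in\ell^1$ define, with the supremum norm in position space,
$$[f]=\int_0^\infty(1+s)^{1/4}\|e^{is\omega}\chi f\|_\infty\,ds,\qquad\|\psi\|_*=\sup_fe^{-[f]}\|e^{a(f)}\psi\| .$$
Cauchy's estimate gives $\|a(f)\psi\|_*\le e[f]\|\psi\|_*$. By (3.1), $[e^{it\omega}\delta_y]\le C\langle t\rangle^{-1/4}$ for $t\ge0$. Hence
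$$\|a_{b(B,t)}^{\otimes m}\psi\|\le\big(C|B|^{1/2}\langle t\rangle^{-1/4}\big)^m\|\psi\|_*.\tag{6.1}$$

A vector with both particles at given sites is *admissible*, with parameters $n$ and $t_*$, in two cases.

- (F) $\|\psi\|\le1$ and $N\le nM^{-1/2}$, where $M\le n\le M^C$. Here $t_*=0$.
- (T) $\|\psi\|_*\le1$. Here $n=M$ and $t_*=\lambda^{-7d}$.

A *history* is obtained from an admissible vector by applying boundedly many factors $U(t,s)$, $1_x(t)$, their mirror versions, and $e^{i\xi N_j}$. All times are nonnegative. A history is *ordered* if the factors of each particle follow one another in time without gaps. A *combination* is a sum or integral of histories with polynomial total weight. Its coefficients may lie in an auxiliary Hilbert space.

By (3.5), $a(e^{it\omega}\delta_y)$ maps a history to a combination, uniformly in $y$. The tails in (3.1) are negligible in $\ell^1$. So the localization argument (3.8) applies to all histories, even though case (T) does not bound the total number of phonons.

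### 6.2 Few phonons are nearby

**Lemma 6.1.** *Let $\varphi$ be a combination and $t_*\le s\le t$.*

- *(a) If $B$ is a ball of radius $r\in[\lambda^{-2},\lambda^{-3}]$, then $N_{B,t}\le nM(\lambda^2r)^2$ on $\varphi$.*
- *(b) Up to a negligible error, $\|(\mathrm{ad}_a^mU(t,s))\varphi\|\le C_m\big(|\log\lambda|^3\sqrt n\,(1+\lambda^2(t-s))\big)^m\|\varphi\|$.*

*Proof.* Let $B$ have radius $r\le\lambda^{-3}$, and let $b=b(B,t)$. Pull $a_b^{\otimes m}$ through a history. Each annihilator ends either at a vertex or on the initial vector.

In the latter case it costs $C(nM^{-1/2})^{1/2}$. In case (T) this follows from (6.1) once $t\ge\lambda^{-6d}$. For a vertex at time $u$, (3.1) gives
$$\|be^{iu\omega}g_y\|\le C\min(1,r/|t-u|)^{3/2}.\tag{6.2}$$
So by (3.6) a vertex costs $C\lambda r$. By (3.7), the following statement holds for $r=\lambda^{-1}$.

> $\mathsf H(r)$: $N_{B,t}\le n$ on all histories, for all balls of radius $r$ and all $t\ge t_r$.

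In case (F) there is no restriction on $t$, here or below. We now increase $r$, omitting negligible errors.

*Free flight.* Assume $\mathsf H(r)$, and let $\tau=r/C\le\lambda^{-2}/n$. Decompose a combination $\varphi$ according to the cube of side $\tau$ containing the particle. The evolved pieces are almost orthogonal by (3.4). Localization and (5.2) give, for intervals after $t_r$,
$$\|(U_J-1)\varphi\|\le C\sqrt n\,\mu_J\|\varphi\|\qquad(|J|\le\tau).\tag{6.3}$$

*Solid angle.* Let $B$ now have radius $r'\ge r$, and let $t\ge t_r+r'^2$. By (6.2), vertices with $|t-u|\ge r'^2M^{-1/2}$ cost $C\lambda r'^{1/2}M^{1/4}$.

Divide the remaining times into blocks of length at most $\tau$. For a block at distance $s$ from $t$, put $\theta=\min(1,r'/s)$. Suppose that the particle is in a given cube of side $r'$. A phonon emitted from it can reach $B$ only if its momentum lies in a ball of radius $C\theta$. Outside that ball, each integration by parts gains $(s\theta^2)^{-1}\le M^{-1/2}$. Lemma 5.1(a) and almost orthogonality of the cubes give
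$$\|bG_J\|\le C\theta\mu_J\tag{6.4}$$
for all $J$ in the block.

*One vertex.* Let $I$ lie in a block. Approximate $[a_b,U_I]$ by a sum over the dyadic subintervals $J$ of one level, with $U_J$ replaced by $-ibG_J$ in the term belonging to $J$. Passing from $J$ to its halves $J_1<J_2$ changes the inserted operator by
$$-i\big[(U_{J_2}-1)\,bG_{J_1}+bG_{J_2}(U_{J_1}-1)\big].$$
All vectors on which these factors act are combinations. By (6.3) and (6.4), each level contributes at most $C\sqrt n\,\theta\mu_I^2\le C\theta\mu_I$. At length of order one, (6.2) bounds the remainder in the same way. Therefore
$$\|[a_b,U_I]\varphi\|\le\gamma_I\|\varphi\|,\qquad\gamma_I=C|\log\lambda|\,\theta\mu_I .$$

*Several vertices.* Given $m$ vertex times in a block $I$, halve intervals until each contains at most one vertex or has length of order one. An interval $J$ with one vertex costs $\gamma_J$. A unit interval with $l$ vertices costs $\gamma_J^l$, by (3.6).

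At each level $\sum_J\gamma_J^2=\gamma_I^2$. Sum over the smallest dyadic interval containing all the vertices, and use induction on $m$. The result is $C_m(|\log\lambda|\gamma_I)^m$.

The sum of $\theta$ over the blocks is at most $C|\log\lambda|\,r'/\tau$. So the total cost per vertex is
$$\gamma=|\log\lambda|^3\lambda r'\tau^{-1/2}+\lambda r'^{1/2}M^{1/4}.$$
If $r'\le\min(rM^{1/2},C\lambda^{-2}/n)$, then $\gamma\le1$ and $\mathsf H(r')$ follows.

After boundedly many steps we reach $\tau=\lambda^{-2}/n$. In case (T) the total waiting time is less than $t_*/2$. One more application gives (a). The same argument with $b=1$ and $\theta=1$ gives (b). ∎

### 6.3 The particle is slow

**Lemma 6.2.** *Fix $\eta>0$. For a history $\varphi$ and $t_*\le s\le t$,*
$$1_{x'}(t)U(t,s)1_x(s)\varphi\approx0\qquad\text{if }|x'-x|>\eta(t-s)+\lambda^{-2}M^{2/3}.\tag{6.5}$$

*Proof.* First let the initial vector have $N\le M^C$. Consider $k=\lceil M^{1/4}\rceil$ steps of length $T=\lambda^{-2}M^{1/4}$. By Lemma 6.1(b) we may insert $1[N\le M^{C'}]$ after each step. Then decompose into cubes of side $\eta'T$ after each step.

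One step between cubes with centres $z,z'$ has norm at most $1$. By Proposition 5.5(a) the norm is $o(1)$ if the cubes do not touch. By (3.4) it is at most $e^{-|z-z'|/2}$ if $|z-z'|\ge CT$.

Weight these norms with $\exp\theta(|z-z'|/T-2d\eta')$. If $\theta$ is large and then $\lambda$ is small, their sum over $z'$ is at most $\frac12$. So a displacement larger than $3d\eta'kT$ has amplitude at most $2^{-k}$.

By Lemma 6.1(a) and localization, this bound extends to all histories, up to a negligible error. Take $3d\eta'=\eta$. Apply the bound to consecutive intervals of length $kT$, and use (3.4) for the remainder. The errors add up. ∎

Put $\ell=\lambda^{-2}M$ and
$$\mathcal K_j(x,s)=\{y:|y-x-s\mathbf u_j|\le3\delta s+3\ell\}.$$
Consider the pull-through expansion of an ordered history that ends with $1_x(t)$. By (6.5), a vertex at time $t-s\ge t_*$ lies within $\delta s+\ell$ of $x$. So by (3.1), up to negligible errors,
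$$\text{a phonon of branch }j\text{ and age }s\text{ lies in }\mathcal K_j(x,s)\text{ at time }t.\tag{6.6}$$

### 6.4 The particle emits

Fix an active branch $j$, and let $U^{[k]}$ be the part of $U$ that changes $N_j$ by $k$.

**Lemma 6.3.** *Let $n=M$, $T=\lambda^{-2}M^6$ and $t\ge2t_*+T$, and fix $K\in\mathbb N$. Let $\varphi$ be obtained from a history $\varphi_0$ by ordered factors of the particle on $[0,t]$, ending with $1_x(t)$. Let $B$ be the ball of radius $M^{1/2}T$ about $x$, in branch $j$ only. Assume that*
$$\|a_{b(B,t')}^{\otimes m}\varphi_0\|\le C_m\qquad(t\le t'\le t+KT).\tag{6.7}$$
*Then*
$$\sum_{k<M^5}\|U^{[k]}(t+KT,t)\varphi\|^2\le C_K\lambda^{cK}.\tag{6.8}$$

*Proof.* Record $N_j$ at time $t$ in an auxiliary register. Let $Y$ be the current value of $N_j$ minus the recorded one, and let $\Theta=1[|Y|\le2M^5]$. The left side of (6.8) is the final probability of $Y<M^5$.

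In the Fourier representation of the register, both the recording and $\Theta$ are expressed through factors $e^{i\xi N_j}$. So all vectors below are combinations.

At time $t_i=t+iT$, localize the particle in a cube of diameter $\ell$ with centre $z$. At most $M^C$ cubes matter. Let $B_z$ be the ball of radius $CKT$ about $z$. In branch $j$, keep only its part $(y-z)\cdot\mathbf u_j\le C\ell$.

By (6.5) and (3.1), $B_z$ contains at time $t_i$ all modes that the particle meets up to $t_K$. So we may localize with $b=b(B_z,t_i)$.

We claim that $B_z$ contains at most $M^4$ phonons of branch $j$. In the pull-through expansion there are four contributions.

- The vector $\varphi_0$ costs $O(1)$, by (6.7).
- Vertices before $t_*$ cost $O(1)$, by (6.2).
- Later vertices of age larger than $C'\ell$ are negligible, by (6.6).
- The remaining vertices cost $C|\log\lambda|^3M^{3/2}$, by Lemma 6.1(b).

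The claim follows from (3.7).

Consequently $Y$ can decrease by at most $M^4$ after $t_i$. If finally $Y<M^5$, we may therefore insert $\Theta$ at $t_1,\dots,t_K$, in this order, with negligible error.

By Lemma 6.1(a), $B_z$ contains at most $M^C$ phonons in all. In a step $\Theta U(t_{i+1},t_i)\Theta$, the number of $j$-phonons in the range of $b$ is at most $5M^5$ at both ends. By Proposition 5.5(b), each of the $K$ steps gains a factor $M^C\lambda^c$. ∎

## 7 Estimates on large scales

### 7.1 Properties of the norm $\|\cdot\|_*$

In this section we use the Schrödinger picture. The pull-through formula reads
$$e^{a(f)}e^{-itH}=U^f(t)\,e^{a(e^{it\omega}f)}.\tag{7.1}$$
Here $U^f$ is the propagator with the additional complex potential $\lambda\langle e^{i(t-u)\omega}f,g_X\rangle$ at time $u$. The time integral of the norm of this potential is at most $C\lambda\varsigma$, where
$$\varsigma=\int_0^t\|e^{is\omega}\chi f\|_\infty\,ds,\qquad\varsigma+[e^{it\omega}f]\le[f].$$
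Hence $e^{-itH}$ is a contraction for $\|\cdot\|_*$. So are $e^{-itL}$, position projections and $e^{i\xi N_j}$.

If $\psi$ is $M'$-local with $M'\ge M_1$, then $\|e^{a(f)}\psi\|\le\exp(M'^{9d}\|\chi f\|_\infty)$. Also $\|e^{it\omega}\chi f\|_\infty\le Ct^{-1/4}[f]$. Together with (7.1) this gives
$$\|e^{-it_0L}\psi\|_*\le1\qquad\text{for }t_0=M'^{37d}.\tag{7.2}$$
The same bound holds with position projections inserted.

### 7.2 Large deviations

**Lemma 7.1.** *Fix $\eta>0$. The following operators have $\|\cdot\|_*$-norm $O(\lambda^K)$ for every $K$:*

- *$1_{x'}e^{-i\Lambda H}1_x$, for $|x'-x|\ge\eta\Lambda$;*
- *$1_{x'}(e^{-i\Lambda H})^{[k]}1_x$, for $k\le0$.*

*Proof.* First consider an ordered history of the particle on $[0,\Lambda]$, of type (T), with boundedly many position projections. By Lemma 6.2, a displacement larger than $\eta\Lambda$ has negligible amplitude.

To follow $N_j$, record its initial value as in Lemma 6.3. By localization and (6.1), it decreases by at most $t_*^{d+1}$ up to time $3t_*$, and its total change is at most $\Lambda^{d+1}$.

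Divide the remaining time into intervals of length $K\lambda^{-2}M^6$. On each of them $N_j$ decreases by at most $M^C$, by Lemma 6.1(a). On each complete interval without a projection it increases by at least $M^5$, by Lemma 6.3. Hypothesis (6.7) holds here by (6.1). Since $\Lambda=t_*^{d+2}$, a total change $\le0$ has amplitude $O(\lambda^{cK-C})$, and $K$ is arbitrary.

Now use (7.1), and expand $U^f$ in the potential to order $K$. The terms of lower order are time integrals of the histories just treated. Their total change of $N_j$ is still $\le0$ in the second case. The term of order $l$ is thus $O(\lambda^K\varsigma^l)$. The remainder is at most $(C\lambda\varsigma)^Ke^{C\lambda\varsigma}$. The norm supplies a factor $e^{-\varsigma}$, so the sum is $O(\lambda^K)$ uniformly in $f$. ∎

**Proposition 7.2.** *If $\|\psi\|_*\le1$, then for all $t\ge0$,*
$$\|1_{x'}e^{-itH}1_x\psi\|\le Ce^{-\Lambda^{-3}(|x'-x|-\delta t)/d},\qquad\|1_{x'}(e^{-itH})^{[k]}1_x\psi\|\le Ce^{\Lambda^{-3}(k-t/2\Lambda)}.$$

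*Proof.* Use the norm $\|\psi\|_{**}=\sup_z\|e^{-|X-z|/\Lambda^6}\psi\|_*$. It satisfies $\|1_x\psi\|_*\le\|\psi\|_{**}\le\|\psi\|_*$. Let $Z$ be $\pm X_i$ or $-N_j$, and write
$$O_t(\zeta)=\zeta^Ze^{-itH}\zeta^{-Z},\qquad O_\Lambda(\zeta)=\sum_k\zeta^kO^{(k)} .$$
Conjugation by the weight changes $\varepsilon(P)$ by $O(\Lambda^{-6})$. So for $|\zeta|=1$ and $t\le\Lambda$, we have $\|O_t(\zeta)\|_{**}\le1+C\Lambda^{-5}$.

For $1/e\le|\zeta|\le e$ we claim the crude bound $\|O_t(\zeta)\|_{**}\le e^{C\Lambda^2}$. Expand in the hopping. The paths from a given site have total weight $e^{Ct}$. Each path contributes a field operator $e^{a^*(h)}e^{-itH_f}e^{a(h')}$, times a scalar of modulus at most one. Here
$$\|h\|+[e^{it\omega}h]+[h']\le Ct,\qquad|\langle f,h\rangle|\le C\lambda\varsigma .$$
The claim follows from the identity $\|e^{a^*(h)}\varphi\|=e^{\|h\|^2/2}\|e^{a(h)}\varphi\|$.

Let $k_0=\lfloor\delta\Lambda/2d\rfloor$ if $Z=\pm X_i$, and $k_0=-1$ if $Z=-N_j$. Put $\theta=\Lambda^{-3}$. For $k_0<k\le\Lambda^3$ we use Lemma 7.1 and finite speed, which also holds in $\|\cdot\|_*$. For larger $k$ we use the crude bound. This gives
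$$\sum_{k>k_0}e^{\theta k}\|O^{(k)}\|_{**}\le\Lambda^{-5}.$$
Apply the maximum principle to $\sum_{k\le k_0}\zeta^{k-k_0}O^{(k)}$ in $|\zeta|\ge1$. We obtain
$$\|O_\Lambda(e^\theta)\|_{**}\le e^{\theta k_0}(1+C\Lambda^{-5})+\Lambda^{-5}\le e^{\theta(k_0+1/2)} .$$
For $t\le\Lambda$, the three circles theorem gives $\|O_t(e^\theta)\|_{**}\le C$. Both estimates now follow by multiplying these bounds. ∎

On a large scale $M\ge\Lambda^6$, Proposition 7.2 gives (6.5) with $\eta=\delta$, and hence (6.6), for ordered histories starting from $\|\psi\|_*\le1$. It also shows that the left side of (6.8) is negligible.

## 8 Proof of Proposition 4.2

Write $W_p(t)\psi$ as a sum, with phases, of the vectors
$$\varphi=\mathsf T_{-x}1[X=x,\ \tilde X=x+z]\,e^{-itL}\psi .$$
Similarly write $W_p(-t')\psi'$ as a sum of vectors $\varphi'$. It suffices to show that $\langle\varphi',(1-\Pi_M)\varphi\rangle\approx0$ for two terms with the same $z$.

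In case (i) of Definition 4.1, we restart at the time $t_0$ of (7.2). From then on Section 6 applies with type (T) on the first scale, and Section 7 applies on large scales. The other pairs are of type (F). There $n=M$ for a regular pair and $n=M^{19}$ for a slow one.

**Location of the phonons.** By (6.6), a phonon of $\varphi$ of branch $j$ and age $s$ lies in
$$\mathcal K_j(0,s)\cup\mathcal K_j(z,s).\tag{8.1}$$
This includes the initial phonons and those emitted during the waiting times, because they start within a distance much smaller than $\delta t$ of the initial position. For $\varphi'$ the same holds with $-\mathbf u_j$ in place of $\mathbf u_j$. In the scalar product, all phonons may therefore be confined to the intersection of the two families of regions.

**Number of phonons.** Suppose that a set $B$ meets the regions (8.1) only for $s\le s_0$, where $\lambda^{-2}\le s_0\le t/2$. Only vertices of age at most $s_0$ then contribute to $N_B$. Each costs at most $C|\log\lambda|^3M^{1/2}\lambda^2s_0$. This follows from Lemma 6.1(b) on the first scale and from (3.6) on large scales. By (3.7),
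$$N_B\le M^{3/2}(\lambda^2s_0)^2\quad\text{on }\varphi.\tag{8.2}$$

**The case $|z|\le\lambda^{-2}M^7$.** The intersection lies in $B_M$, so
$$\langle\varphi',\varphi\rangle\approx\langle\Gamma(1_{B_M})\varphi',\Gamma(1_{B_M})\varphi\rangle .$$
By (8.2) with $s_0=C\lambda^{-2}M^8$, we may insert $1[N\le M^{18}]$. We may also replace $1_{B_M}$ by $1_{B_M}\chi$, since emitted modes are fixed by $\chi$ and the initial ones are far from $B_M$. The result is $\langle\varphi',\Pi_M\varphi\rangle$.

**The case $|z|>\lambda^{-2}M^7$.** Here $\Pi_M\varphi=0$. Choose an active branch $j$ transversal to $z$. By (3.2), the intersection in this branch lies within $C\ell$ of $0$ or of $z$. By (8.2) with $s_0=C'\ell$, we may insert $1[N_j\le M^4]$ in the scalar product. It remains to show that $N_j\ge M^5$ on $\varphi$.

Let $T=\lambda^{-2}M^6$, and fix both positions at time $t-KT$. By (3.4) they are within $CKT$ of the final ones. We claim that (6.8) holds for the evolution of the particle over $[t-KT,t]$.

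On large scales this is Proposition 7.2. On the first scale, use the commutativity of the two evolutions to apply the mirror factors up to time $t-KT$ first. Call the result $\varphi_0$. We check (6.7).

By (6.6) for the mirror and by (3.2), its $j$-phonons miss the ball of radius $M^{1/2}T$ about the particle. In type (F) this includes the initial phonons. In type (T), the initial vector and the vertices before $t_*$ cost $O(1)$, by (6.1) and (6.2). So Lemma 6.3 applies.

Finally, localize the two evolutions over $[t-KT,t]$ in disjoint balls. The particle leaves at least $M^5$ phonons of branch $j$ in the modes of its ball, and the mirror does not act on these. Since $K$ is arbitrary, $N_j\ge M^5$ on $\varphi$. ∎

## 9 Proof of Proposition 4.3

The operator bounds of Section 5 concern translation invariant operators whose fibers depend continuously on $p$. They therefore hold in the fiber $p=0$. By Lemma 6.1(b) and (3.4), a bound $N\le M^C$ persists, with a larger $C$, for times up to $\lambda^{-2}M^C$.

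### 9.1 Emitted phonons are not reabsorbed

**Lemma 9.1.** *Let $t\le\lambda^{-2}M^C$, let $J$ be a long interval after $t$, and let $\|f\|_{C^1}\le C$. On $N\le M^C$,*
$$\|G_J^*f(P)\,[a,\tilde U(t,0)U(t,0)]\|\le\lambda^{c_1/3}\mu_J .$$

*Proof.* Write $[a,\tilde UU]=[a,\tilde U]U+\tilde U[a,U]$, and note that $G_J^*f(P)$ commutes with $\tilde U$.

By (3.5), the first term is a double time integral of $\tilde\zeta$. It is evaluated at the difference of the positions of the two particles, and these commute. Its norm is therefore at most
$$C\lambda^2\int_Jds\int_0^tdu\,\langle s-u\rangle^{-3/2}\le C\lambda\mu_J .$$

In the second term, replace $U$ by $\mathcal V_\nu$ with $\mu\sim\lambda^{c_1}$. By Lemma 5.4 the error is $M^C\mu^{1/2}\mu_J$. The product $\mathcal A_{\nu0}$ commutes with $a$. For the terms of (5.3), one ordering is small by (5.1) and the other by Lemma 5.1(c). ∎

From now on we use the coarser step $\mu\sim\lambda^{c_2}$, of length $\tau=\mu^2\lambda^{-2}$. Let $T=T_{M_0}$ and $\psi_t=\tilde U(t,0)U(t,0)\psi$. Suppose that $\psi$ is $M$-local and $T/3\le t\le T$. Then
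$$\|A_JS^k\psi_t\|\le C\lambda^{c_1/3}\mu_J\qquad\text{for long }J\subset[t+k\tau,\,t+(k+1)\tau].\tag{9.1}$$
The same holds for the mirror.

Indeed, Lemma 9.1 leaves only the term in which $a$ acts on $\psi$. If $k\tau\ge\ell$, then $S^k$ is negligible. Otherwise the vertex lies within $C\ell$ of the particle at time $t$, whereas by (8.1) the initial phonons are at distance at least $cT$.

If $\psi$ lies in the vacuum sector, this term is absent. Then (9.1) holds for all $t\le\lambda^{-2}M^{11}$.

### 9.2 The vacuum component

Let $I=[t,t+\tau]$. By Lemma 5.2 and (9.1), up to $O(\mu^{5/2})$,
$$P_{\rm vac}\psi_{t+\tau}=P_{\rm vac}(\tilde S+\tilde V^-)(S+V^+)\psi_t=(\tilde SS+\tilde G_I^*G_I)P_{\rm vac}\psi_t .$$
On the vacuum sector of the fiber $p=0$ we have $\tilde SS=e^{-\mu^2w}$. Moreover,
$$\tilde G_I^*G_I=\lambda^2\int(\tau-|s|)_+\,e^{-is\varepsilon}\tilde\zeta(\cdot,s)e^{is\varepsilon}\,ds=\mu^2(\mathcal L_s+w)+O(\lambda\mu),$$
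by (A.1) below and (3.1). Hence
$$P_{\rm vac}\psi_{t+\tau}=e^{\mu^2\mathcal L_s}P_{\rm vac}\psi_t+O(\mu^{5/2}).$$
Summing the errors proves (4.1).

For $M$-local $\psi$, iterate from $T/3$ to $s=2T/3$. Use the gap of $\mathcal L_s$, and the fact that $\Omega_\beta$ is invariant and $O(\lambda)$-close to the ground state of $\mathcal L_s$. We obtain
$$P_{\rm vac}W_0(s)\psi=P_\beta\psi+O(\lambda^c).\tag{9.2}$$

### 9.3 The other components escape

Write $(1-P_{\rm vac})\psi_s=a^*\eta$, with $\eta=(N+1)^{-1}a\psi_s$. Both $\eta$ and $a^*\eta$ inherit (9.1) from $\psi_s$.

On such vectors the expansion $\mathcal A_{k0}=S^k+\sum_l\mathcal A_{kl}V_l^-S^{l-1}$ shows that $\mathcal V_\nu=\mathcal C_{\nu0}+O(\nu^C\lambda^{c_1/3})$. The error is small because $c_2\ll c_1$. The product $\mathcal C_{\nu0}$ commutes with $a^*$.

Apply Lemma 5.4 and project onto $N\le M^C$. This gives $[U(T,s),a^*]\eta=O(\lambda^c)$, and the same for the mirror. By the adjoint of (3.5), $[\tilde U,a^*]$ commutes with $U$. So the estimate also holds for $\tilde UU$.

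Return to the Schrödinger picture, and let $W_0$ act freely on the extra factor $\mathfrak h$. For $M$-local $\psi'$ we have shown that
$$\langle\psi',W_0(T/3)(1-P_{\rm vac})W_0(s)\psi\rangle=\langle W_0(-T/3)a\psi',\eta\rangle+O(\lambda^c).$$
Consider the position of the distinguished phonon relative to the particle, in branch $j$. By (6.5) and (3.1), in the left vector it lies within $C\delta T$ of $-T\mathbf u_j/3$. In $\eta$ it lies within $C\delta T$ of the ray $\mathbb R_+\mathbf u_j$.

These regions are disjoint, so the scalar product is negligible. With (9.2), this gives $\epsilon(M_0)\le\lambda^c$. ∎

## Appendix A: The jump process

**Lemma A.1.**

- *(a) For smooth $f$ and $\eta>0$ there is a smooth $h$ with $|\mathcal Lh+f-\pi(f)|\le\eta$.*
- *(b) $\mathcal L_s$ is self-adjoint and nonpositive, and $0$ is a simple isolated eigenvalue.*

*Proof.* Call $k\to k-q$ a jump if $g(q)\neq0$ and $\Delta(k,q)=0$. This relation is symmetric. By Assumption B(1) it is stable under small changes of $k$. By Assumption C the jumps from any point fill a nonempty hypersurface.

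Consider two jumps $k\to k'\to k''$ from a fixed $k$. The map to $k''$ is a submersion unless $\nabla\omega(k'-k'')-\nabla\varepsilon(k')$ is normal to the first hypersurface at $k'$. This cannot happen for all $k''$ on a hypersurface, since $\nabla\omega$ is a local diffeomorphism and $d-1\ge2$.

So the two-step kernel dominates a multiple of Lebesgue measure on a ball, uniformly for starting points near $k$. Each communicating class thus has an interior point, and by stability it is open. Since the torus is connected, there is only one class.

It follows that every invariant probability measure has full support, and so dominates a multiple of Lebesgue measure on one fixed ball. Distinct ergodic measures are mutually singular. Hence $\pi$ is the only invariant probability measure.

Time averages of continuous functions therefore converge uniformly. For (a), take $h=\int_0^T(1-t/T)e^{t\mathcal L}(f-\pi(f))\,dt$ with $T$ large.

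For (b), note that $e^{-\beta\varepsilon(k)/2}g^2e^{\beta\varepsilon(k-q)/2}=g\tilde g$ on the shell. This gives
$$\mathcal L_s+w=\int_{\mathbb R}e^{-is\varepsilon}\,\tilde\zeta(\cdot,s)\,e^{is\varepsilon}\,ds,\tag{A.1}$$
where $\tilde\zeta(\cdot,s)$ multiplies in position space. By (3.1) this is a norm convergent integral of compact operators. Since $\min w>0$, the spectrum near $0$ is discrete. The kernel is one-dimensional by ergodicity. ∎

## Appendix B: The examples

Call $q$ a *threshold* if $\Delta(k,q)=0$ and $\nabla_q\Delta(k,q)=0$ for some $k$. Let $\mathcal N$ consist of $q=0$, the thresholds, and the points where Assumption A fails.

**Transversality.** Put $k'=k-q$, and regard
$$F_1=(\varepsilon(k')-e_1)^2-\omega(k-k')^2,\qquad F_2=\varepsilon(k'+p)-\varepsilon(k')-e_2$$
as Laurent polynomials in $z_i=e^{ik_i'}$, with constants $e_1,e_2$. For each choice of signs, the top degree part of $F_1$ in the variables $z_i^{\pm1}$ is a multiple of $(\sum_iz_i^{\pm1})^2$. In particular $F_1\not\equiv0$, so $\Delta(k,\cdot)$ is nowhere locally constant.

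Suppose that B(2) fails for some $p\ne0$. Then $F_1$ and $F_2$ have a nontrivial common factor.

If some $p_i=0$, this factor does not depend on $z_i$. It then divides the coefficient of $z_i^2$ in $F_1$, which is a constant. This is a contradiction.

If all $p_i\neq0$, then $F_2$ is irreducible. Otherwise its two roots in $z_1$ would be Laurent polynomials with constant product, hence monomials, whereas their sum has at least four terms. So $F_2$ divides $F_1$. Comparing top degree parts shows that all the numbers $e^{\pm ip_i}$ are equal. Thus $p=(\pi,\dots,\pi)$, which is a critical point of $\omega$ and lies in $\mathcal N$.

So Assumptions A and B hold whenever $\operatorname{supp}\phi$ avoids $\mathcal N$.

**Thresholds.** Shifting $k'$ by $(\pi,\dots,\pi)$ changes the sign $\sigma$. So $q$ is a threshold exactly when, for some $k'$,
$$\nabla\varepsilon(k')=\nabla\omega(q),\qquad\varepsilon(k'+q)-\varepsilon(k')=\omega(q).$$
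For $m_p<4$ the first equation has $2^d$ solutions $k'(q)$, analytic for $q\ne0$. On the axis $q=(s,0,\dots,0)$, with $u=\sin^2(s/2)$, elimination of $k'$ gives
$$16u^2(m^2+u)=m_p^2\,(m^4+2m^2u^2+u^3).\tag{B.1}$$
If $m=0$, this has no positive solution. If $m>0$ and $m_p$ is small, it has exactly one, $u_*=\sin^2(s_*/2)$, which is of order $m_p$.

On the axis, Assumption A holds for $0<|s|<\pi$ if $m=0$, and for small $s\ne0$ if $m>0$. So $\mathcal N\setminus\{0\}$ is a finite union of zero sets of nonzero analytic functions, and $\mathcal N$ is a closed null set.

**Fermi Golden Rule.** On the axis the shell equation is
$$4|\sin(s/2)\sin(k_1-s/2)|=m_p\,\omega .$$
If $m=0$, it is solved by $s=2k_1\pm2\arcsin(m_p/4)$. For $m_p\neq2\sqrt2$, at least one of these is not a multiple of $\pi$.

If $m>0$, the intermediate value theorem gives a positive and a negative solution of size $O(\sqrt{m_p})$. Suppose that they were $\pm s_*$. Then $\sin2k_1=0$.

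- If $\cos k_1=0$, then $2\sin s_*=m_p\omega$. This is impossible, since $s_*$ is of order $\sqrt{m_p}$.
- If $\sin k_1=0$, then $16u_*^2=m_p^2(m^2+u_*)$. With (B.1) this forces $u_*\in\{0,1\}$, which is also impossible.

So every shell has a point outside $\mathcal N$. By the implicit function theorem and compactness, one compact set disjoint from $\mathcal N$ meets every shell. Assumption C holds as soon as $\phi$ is nonzero on that set. ∎

## References

1. W. De Roeck, A. Kupiainen, *Diffusion for a quantum particle coupled to phonons in $d\ge3$*, Commun. Math. Phys. 323 (2013), 889–973.
2. W. De Roeck, J. Fröhlich, *Diffusion of a massive quantum particle coupled to a quasi-free thermal medium*, Commun. Math. Phys. 303 (2011); arXiv:0906.5178.
3. L. Erdős, *Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field*, J. Stat. Phys. 107 (2002); arXiv:math-ph/0108025.
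4. H. Araki, E. J. Woods, *Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas*, J. Math. Phys. 4 (1963).
5. W. De Roeck, J. Fröhlich, A. Pizzo, *Quantum Brownian motion in a simple model system*, Commun. Math. Phys. 293 (2010); arXiv:0810.4537.
6. W. De Roeck, J. Fröhlich, K. Schnelli, *Quantum diffusion with drift and the Einstein relation I*, arXiv:1306.4366.
7. Y. Kang, J. Schenker, *Diffusion of wave packets in a Markov random potential*, J. Stat. Phys. 134 (2009).
8. L. Erdős, M. Salmhofer, H.-T. Yau, *Quantum diffusion for the Anderson model in the scaling limit*, Ann. Henri Poincaré 8 (2007), 621–685.
9. A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.
10. L. Accardi, Y. G. Lu, I. Volovich, *Non-commutative (quantum) probability, master fields and stochastic bosonization*, arXiv:hep-th/9412241; L. Accardi, S. Kozyrev, I. Volovich, *Dynamical $q$-deformation in quantum theory and the stochastic limit*, arXiv:math/9807137.
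11. A. Black, R. Drogin, F. Hernández, *Tail bounds for the Dyson series of random Schrödinger equations*, arXiv:2502.02566.
12. T. Lyons, *Differential equations driven by rough signals*, Rev. Mat. Iberoamericana 14 (1998).
13. V. Jakšić, C.-A. Pillet, *On a model for quantum friction III*, Commun. Math. Phys. 178 (1996).
14. J. Dereziński, V. Jakšić, C.-A. Pillet, *Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states*, Rev. Math. Phys. 15 (2003).
15. P. Lax, R. Phillips, *Scattering Theory*, Academic Press, 1967.
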